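\documentclass[11pt,reqno]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\C}{\mathbb C}
\newcommand{\g}{\mathfrak g}
\newcommand{\fa}{\mathfrak a}
\newcommand{\V}{\mathbb V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\FT}{\mathrm{FT}}
\newcommand{\crit}{\mathrm{crit}}
\newcommand{\rel}{\mathrm{rel}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\str}{\operatorname{str}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Rep}{\operatorname{Rep}}

\begin{document}
\title{Hook-type duality at the critical level}
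\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Creutzig, Dai and Song conjectured four isomorphisms between hook-type $W$-(super)algebras at the critical level and the large level limits of their Feigin--Frenkel duals. They proved two of them when the affine subalgebra has rank one. We prove all four in every rank, together with their analogues in type $C$. On the superalgebra side we treat both the Drinfeld--Sokolov reduction at the critical level and a renormalized specialization. The affine Feigin--Tipunin algebras in the conjecture are constructed and shown to be simple. As a consequence, the Segal--Sugawara vectors of Molev and Ragoucy generate the center of the affine vertex superalgebra of $\mathfrak{gl}_{N|m}$ at the critical level, for all $N$ and $m$.
\end{abstract}
\maketitle

\section{Introduction}

Let $\g$ be a basic classical Lie superalgebra, $f\in\g$ an even nilpotent element, and $W^k(\g,f)$ the associated $W$-algebra. If $\g$ is a Lie algebra and $f$ is principal, Feigin--Frenkel duality exchanges the critical level with the level $\infty$. This is how the center of the affine vertex algebra $V^{\crit}(\g)$ is determined \cite{FF}. For $f$ of hook type, the dual object is a $W$-superalgebra. We consider the following dual pairs, where $m\geq1$ and $N_1\geq1$.
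\[
\begin{array}{c|c|c|c|c|c}
\text{type}&G&\g_1&\g_2&N_1&N_2\\ \hline
A&GL_m&\mathfrak{sl}_{n+m}&\mathfrak{sl}_{n+m|m}&n&n+m\\
B&SO_{2m}&\mathfrak{so}_{2(n+m)+1}&\mathfrak{osp}_{2m|2(n+m)}&2n+1&2(n+m)\\
C&Sp_{2m}&\mathfrak{sp}_{2(n+m)}&\mathfrak{osp}_{2(n+m)+1|2m}&2n&2(n+m)+1
\end{array}
\]
The natural representation of $\g_i$ is $\C^{N_i}\oplus U_0$, with $U_0$ the natural representation of $G$. The element $f_i\in\g_i$ is a single Jordan block on $\C^{N_i}$ and is zero on $U_0$. Both $W$-algebras contain currents of $\fa=\operatorname{Lie}G$. At generic dual levels their affine cosets agree \cite{CL1,CL2,CLNS}. At irrational levels each algebra is obtained from the other by relative semi-infinite cohomology against a kernel vertex algebra \cite{CLNS,Mo}.

Creutzig, Dai and Song \cite[(1.1)--(1.4)]{CDS} conjectured what becomes of this in types $A$ and $B$ when one of the two levels is critical. The kernel is to be replaced by an affine Feigin--Tipunin algebra $\FT[\fa,\pm1]$. Their main theorem proves the two statements in which $\g_1$ is critical, for $m=1$. In that case $\FT[\fa,\pm1]$ is a lattice vertex superalgebra. They also treat the $N=2$ algebra of central charge $3$, which is the smallest case where $\g_2$ is critical. The purpose of this paper is to prove the conjecture for all $m$.

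\subsection{Hook-type duality at the critical level}

Put $U=U_0\oplus U_0^*$ in type $A$ and $U=U_0$ otherwise. Define invariant forms on $\fa$ by
\[
(x,y)=\tfrac12\tr_U(xy),\qquad k_\pm=-\tfrac12(\text{Killing form})\pm(\ ,\ ).
\]
Let $L_\lambda$ run over the simple $G$-modules, and let $-1\in G$ act on $L_\lambda$ by $(-1)^{|\lambda|}$. Write $\V^\pm_\lambda$ for the Weyl module of level $k_\pm$ induced from $L_\lambda$, and $V^\pm=\V_0^\pm$.

\begin{theorem}\label{thm:FT}
Up to isomorphism there is a unique simple vertex superalgebra $A_\pm=\FT[\fa,\pm1]$ which is a conformal extension of $V^\pm$, carries an action of $G$ by automorphisms fixing $V^\pm$, and decomposes as
\[
A_\pm=\bigoplus_\lambda L_\lambda\otimes\V^\pm_{\lambda^*},
\]
the summand indexed by $\lambda$ having parity $|\lambda|$.
\end{theorem}

This is the decomposition prescribed in \cite{CDS}. The centerless large level limit $W_\infty(\g_i,f_i)$ is the free field algebra on $U$ with generators of weight $(N_i+1)/2$. They are even for $i=1$ and odd for $i=2$; see Section~\ref{sec:limits}. Let $W_{-h_1^\vee}(\g_1,f_1)$ be the centerless quotient of $W^{\crit}(\g_1,f_1)$.

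For $\g_2$ there are two meanings of the critical level, and the conjecture is stated for both, each with a suitable limit on the dual side \cite[Remark 1.1]{CDS}. One is the Drinfeld--Sokolov reduction $W^{\crit}(\g_2,f_2)$. The other is a different specialization of the one-parameter family, which we make precise as follows. Divide the odd fields by $\sqrt{k+h_2^\vee}$, take the subalgebra generated by these and the even fields, and then set $k=-h_2^\vee$. Proposition~\ref{prop:lattice} shows that this preserves the character. We write $W_{-h_2^\vee}(\g_2,f_2)$ for the centerless quotient of the result. For $\mathfrak{sl}_{2|1}$ it is the $N=2$ algebra of central charge $3$.

\begin{theorem}\label{thm:main}
For every pair in the table there are isomorphisms of vertex superalgebras
\begin{align}
(W_\infty(\g_2,f_2)\otimes A_-)^G&\cong W_{-h_1^\vee}(\g_1,f_1),\label{eq:1}\\
H^{\rel,p}\bigl(\fa,W_{-h_1^\vee}(\g_1,f_1)\otimes A_+\bigr)&\cong\delta_{p,0}\,W_\infty(\g_2,f_2),\label{eq:2}\\
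(W_\infty(\g_1,f_1)\otimes A_+)^G&\cong W_{-h_2^\vee}(\g_2,f_2),\label{eq:3}\\
H^{\rel,p}\bigl(\fa,W_{-h_2^\vee}(\g_2,f_2)\otimes A_-\bigr)&\cong\delta_{p,0}\,W_\infty(\g_1,f_1).\label{eq:4}
\end{align}
All of these algebras are simple.
\end{theorem}

The partner of the Drinfeld--Sokolov reduction is a commutative algebra $B$, namely the classical limit of $W^k(\g_1,f_1)$ modulo the currents of $\fa$.

\begin{theorem}\label{thm:DS}
For every pair in the table,
\[
(B\otimes A_+)^G\cong W^{\crit}(\g_2,f_2),\qquad
H^{\rel,p}\bigl(\fa,W^{\crit}(\g_2,f_2)\otimes A_-\bigr)\cong\delta_{p,0}\,B.
\]
The center of $W^{\crit}(\g_2,f_2)$ is $B^G$.
\end{theorem}

In particular $W^{\crit}(\g_2,f_2)$ has $V^+$ as its simple graded quotient, so the renormalization in \eqref{eq:3} is necessary.

\subsubsection{Consequences for centers and representation theory}

Molev and Ragoucy \cite{MR} constructed central elements of $V^{\crit}(\mathfrak{gl}_{N|m})$ and conjectured that they generate the center. This was proved for $\mathfrak{gl}_{1|1}$ in \cite{MM}, for $\mathfrak{gl}_{2|1}$ in \cite{AN}, and for $\mathfrak{gl}_{N|1}$ in \cite{AFN}. An orthosymplectic version is \cite[Conjecture 2.3]{MN}.

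\begin{theorem}\label{thm:center}
For $N\geq m\geq1$, the center of $V^{\crit}(\mathfrak{gl}_{N|m})$ is generated as a differential algebra by the Segal--Sugawara vectors $w_1,w_2,\dots$ of \cite{MR}. It is isomorphic to
\[
\C[\partial^pw_r\mid p\geq0,\ 1\leq r\leq N-m]\otimes\C[J_\infty(\C^m\oplus\C^{m*})]^{GL_m}.
\]
For $l\geq m\geq1$, the center of $V^{\crit}(\mathfrak{osp}_{2l+1|2m})$ is generated by the vectors of \cite{MN}.
\end{theorem}

Corollary~\ref{cor:modules} extends to all $m$ the description of modules by an exterior algebra given in \cite{CDS}. In type $A$, the self-extension algebra of the vacuum is the coordinate ring of the $N_2\times N_2$ matrices of rank at most $m$.

\subsubsection{Methods and earlier work}

Algebras such as $A_\pm$ were predicted in \cite{CG}, and were constructed for $\mathfrak{sl}_2$ above the critical level in \cite{ACGY}. We obtain them by transporting $\C[G]$ along a symmetric tensor equivalence, as Beilinson and Drinfeld do for the chiral Hecke algebra (see \cite{FB}). The reconstruction theorem of Section~\ref{sec:rec} is a non-abelian version of \cite[Section 4]{CDS}. It uses the idea of \cite{AG} that chiral differential operators on $G$ are a unit for semi-infinite cohomology. From \cite{CDS} we also take the plan of locating free fields in the cohomology and comparing characters. Our proofs need no explicit OPEs. Computing the center of $V^{\crit}(\g)$ inside a $W$-superalgebra is the method of \cite{AN,AFN}.

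\subsubsection{Open questions}

We characterize $A_\pm$ by its decomposition and simplicity, and do not prove that it is a limit of the kernels of \cite{Mo}. The hook-type pairs that exchange $\mathfrak{so}_{2m+1}$ with $\mathfrak{osp}_{1|2m}$ are not treated. Neither are the centers for the remaining orthosymplectic superalgebras.

\section{Background}

\subsection{Conventions}

Gradings are by Hamiltonians with eigenvalues in $\frac12\mathbb Z$. The \emph{symbol} $\bar v$ of $v\in V$ is its image in $V/C_2(V)$. Characters are traces, without signs, of $q^H$ times an element of the maximal torus of $G$. We write $\C[\epsilon]$ for the dual numbers, with $\partial\epsilon=0$.

The weights of $U$ are $\pm\varepsilon_1,\dots,\pm\varepsilon_m$, where the $\varepsilon_i$ are orthonormal. The Weyl vector $\rho$ of $\fa$ has coordinates $\rho_i=\frac{m+1}2-i$, $m-i$, $m+1-i$ in types $A$, $B$, $C$ respectively. Put
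\[
s=N_2-N_1=2\rho_1+1,\qquad C(\lambda)=(\lambda,\lambda+2\rho)\equiv s|\lambda|\pmod 2 .
\]
The top space of $\V_\lambda^\pm$ has conformal weight $\pm C(\lambda)/2$. Let $D$ be the Weyl denominator, and let $\nabla$ be the operator on characters that multiplies $\ch L_\lambda$ by $q^{C(\lambda)/2}$.

Let $E=\{2,3,4,\dots\}$ in type $A$ and $E=\{2,4,6,\dots\}$ otherwise. Put $E_i=\{r\in E\mid r\leq N_i\}$. Throughout the paper, $j$ is the least element of $E_2\setminus E_1$. Let $Z_i$ be the differential polynomial algebra on generators $w_r$ of weight $r\in E_i$.

\subsection{Hook-type $W$-algebras}\label{sec:W}

We use the Dynkin grading, and write the level as the critical level plus $\kappa$ times the supertrace form. Let $S=f_i+\g_i^{e}$ be the Slodowy slice and $p_r(\xi)=\str\xi^r$, with $\C^{N_i}$ counted positively. We use the following known facts.

\smallskip
(W1) \cite{KW} The $W$-algebra is defined over $\C[\kappa]$, compatibly with specialization. It is freely strongly generated by the currents $J^x$ $(x\in\fa)$, one even $G$-invariant field of each weight $r\in E_i$, and fields $\Gamma_u$ $(u\in U)$ of weight $(N_i+1)/2$. The $\Gamma_u$ are even for $i=1$ and odd for $i=2$.

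At $\kappa=0$, the level of the currents is $-\frac12$ times the supertrace form on the sum of the Dynkin components of degrees $0$ and $\frac12$. Up to trivial summands this $\fa$-module is $\fa\oplus U$. So the level is $k_-$ for $i=1$ and $k_+$ for $i=2$.

\smallskip
(W2) \cite{Na} The associated graded algebra for the Li filtration is $\C[J_\infty S]$, obtained from $\C[J_\infty\g_i]$ by Hamiltonian reduction. Hence symbols are functions on $S$. Central elements of $V^{\crit}(\g_i)$ give central elements of $W^{\crit}(\g_i,f_i)$, and on leading terms this map is restriction to $J_\infty S$.

\smallskip
(W3) For each $r\in E$ there is a central element $w_r\in V^{\crit}(\g_i)$ of weight $r$ with symbol $p_r$. See \cite{FF} for $\g_1$, and \cite{MR,MN} for $\g_2$, using Newton's identities to pass to power sums. The center of $V^{\crit}(\g_1)$ is $Z_2$, and $W^{\crit}(\g_1,f_1)$ is free over it \cite{Ar}. The algebra $W_{-h_1^\vee}(\g_1,f_1)$ is the quotient by the ideal generated by the $w_r$.

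\smallskip
The points of $S$ fixed by $-1\in G$ are block diagonal matrices $(y,x)$. Here $x\in\fa\subset\End U_0$ is arbitrary, and the symbols of the currents are linear coordinates for it. The block $y$ lies in a Kostant slice, so it is determined by its characteristic polynomial. In type $A$ the only constraint is $p_1(y,x)=0$. In types $B$ and $C$ the only constraint is that $\det(1-\zeta y)$ be even in $\zeta$.

By Kostant's theorem, the $p_r$ with $r\in E_i$ are coordinates on the locus $x=0$. Therefore, at $\kappa=0$, we may and do take $w_r$ $(r\in E_i)$ as the $G$-invariant generators in (W1).

\subsection{Large level limits}\label{sec:limits}

Consider the regular family of \cite{CL1} with parameter $1/k$, whose limit is the commutative algebra $\C[J_\infty S]$. For $i=1$, its quotient by the currents is
\[
B=Z_1\otimes\C[\partial^p\beta_u\mid p\geq0,\ u\in U],
\]
where $\beta_u$ is even, linear in $u$, and of weight $(N_1+1)/2$.

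Alternatively, follow \cite[Section 5.2]{CDS} and multiply the $\Gamma_u$ by $\sqrt k$ before taking the limit. All other generators then become central. The quotient by them is $F_i:=W_\infty(\g_i,f_i)$. It is freely generated by fields $X_u$ of weight $(N_i+1)/2$ and of the parity of $\Gamma_u$, with
\[
X_u(z)X_v(w)\sim\langle u,v\rangle(z-w)^{-N_i-1}.
\]
The form is nondegenerate by \cite{CL1,CL2}, so $F_i$ is simple. In each case, the $G$-invariant forms on $U$ with the symmetry required by this OPE make up a one-dimensional space.

The next identity is the character form of the generic duality \cite{CL1,CL2,CLNS}. We give a direct proof.

\begin{lemma}\label{lem:char}
$\nabla(\ch Z_1\cdot\ch F_1)=\ch Z_2\cdot\ch F_2$.
\end{lemma}

\begin{proof}
Put $t=q^{(N_1+1)/2}$ and
\[
\phi(x)=\frac1{(tx;q)_\infty(t/x;q)_\infty},\qquad \psi(x)=(-tq^{1/2}x;q)_\infty(-tq^{1/2}/x;q)_\infty .
\]
Then $\ch F_1=\prod_i\phi(x_i)$. The operator $x^r\mapsto q^{r^2/2}x^r$ sends $\phi$ to $\psi/(t^2;q)_\infty$. Indeed, for $r\geq0$ the coefficient of $x^{\pm r}$ in this assertion is the limiting case
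\[
(t^2;q)_\infty\sum_{l\geq0}\frac{t^{2l}}{(q;q)_l(q;q)_{l+r}}=\sum_{l\geq0}\frac{t^{2l}q^{l(l+r)}}{(q;q)_l(q;q)_{l+r}}
\]
of Heine's transformation. The same operator therefore sends $x^b\phi(x)$ to $q^{b^2/2}x^b\psi(q^bx)/(t^2;q)_\infty$. By the Weyl character formula,
\[
D\cdot\nabla\ch F_1=\frac{\ch F_2}{(t^2;q)_\infty^m}\sum_w\sgn(w)\prod_ig_{(w\rho)_i}(x_i),
\]
where $g_b(x)=x^b(-tq^{1/2+b}x;q)_{\rho_1-b}\,(-tq^{1/2-b}/x;q)_{\rho_1+b}$. The sum is anti-invariant and its exponents lie in $[-\rho_1,\rho_1]$. So it equals $KD$ with $K$ independent of $x$.

Evaluate at $x_i=-t^{-1}q^{1/2-\rho_i}$. Since $g_b(x_i)=0$ for $b<\rho_i$, only $w=1$ contributes. It gives $x^\rho\prod_i(q;q)_{i-1}(t^2;q)_{\rho_1+\rho_i}$. In $D=x^\rho\prod_{\alpha>0}(1-x^{-\alpha})$, the roots $\varepsilon_i-\varepsilon_l$ contribute $\prod_i(q;q)_{i-1}$, and a root $\varepsilon_i+\varepsilon_l$ contributes $1-t^2q^{\rho_i+\rho_l-1}$. Hence $K=\prod_i(t^2;q)_{e_i}$, with $e_i=m-i$, $2\rho_i$, $2\rho_i-1$ in types $A$, $B$, $C$. The numbers $N_1+1+e_i$ run through $E_2\setminus E_1$, so $K/(t^2;q)_\infty^m=\ch Z_2/\ch Z_1$.
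\end{proof}

\section{The affine Feigin--Tipunin algebras}

Let $\KL_\pm$ be the category of $\widehat\fa$-modules of level $k_\pm$ on which $\fa[t]$ integrates to the arc group $J_\infty G$.

\begin{lemma}\label{lem:ss}
At level $k_\pm$, the Weyl module induced from any finite-dimensional simple $\fa$-module is simple. Every object of $\KL_\pm$ is a direct sum of modules $\V^\pm_\lambda$.
\end{lemma}

\begin{proof}
The center of $\fa$ contributes a Fock module of nonzero level, which is simple. For the semisimple part we use the Jantzen sum formula for the deformation of the level. It is obtained from the Kac--Kazhdan determinant \cite{KK} by omitting the factors of the finite roots and taking the alternating product along the BGG resolution of $L_\lambda$. It says that the characters of the proper terms of the Jantzen filtration add up to
\[
q^{\pm C(\lambda)/2}\,\ch V^\pm\sum_{(\alpha,r,l)}q^{rl(\alpha,\alpha)/2}\,\frac1D\sum_w\sgn(w)e^{w(\lambda+\rho-r\alpha)} .
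\]
Here $\alpha$ is a root and $r,l$ are positive integers with $r=\langle\lambda+\rho,\alpha^\vee\rangle\pm l$. The triple corresponds to the affine root $\alpha+\frac12l(\alpha,\alpha)\delta$; note that $(\alpha,\alpha)\in\{2,4\}$. The involution $(\alpha,r,l)\mapsto(\mp\alpha,l,r)$ preserves the set of triples and the power of $q$. It replaces $\lambda+\rho-r\alpha$ by its reflection in $\alpha$. So the sum vanishes and the Weyl module is simple.

Being simple, $\V_\mu^\pm$ is the contragredient of $\V_{\mu^*}^\pm$, and is thus cofree over $t\fa[t]$. It is therefore an injective $J_\infty G$-module, and $\operatorname{Ext}^1_{\KL_\pm}(\V_\lambda^\pm,\V_\mu^\pm)=0$ by Frobenius reciprocity. Finally, a finitely generated object is a quotient of a module induced from a finite-dimensional $J_\infty G$-module, and the latter has a finite filtration by Weyl modules.
\end{proof}

Let $\cK_\pm\subset\KL_\pm$ consist of the objects of finite length.

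\begin{prop}\label{prop:tannaka}
The category $\cK_\pm$ is a vertex tensor category. If the braiding on $\V_\lambda^\pm\boxtimes\V_\mu^\pm$ is multiplied by $(-1)^{|\lambda||\mu|}$, there is a symmetric tensor equivalence $\Rep G\simeq\cK_\pm$ with $L_\lambda\mapsto\V_\lambda^\pm$.
\end{prop}

\begin{proof}
We omit the signs $\pm$ on modules. By \cite{CY}, the finite length generalized modules of a vertex operator algebra form a vertex tensor category, provided its simple ordinary modules are $C_1$-cofinite and its grading-restricted generalized Verma modules have finite length. Lemma~\ref{lem:ss} gives both conditions for $V^\pm$. A fusion product is spanned by the coefficients of an $\fa$-equivariant intertwining operator, so $\cK_\pm$ is closed under fusion. Since Weyl modules are also contragredient Weyl modules, taking the leading coefficient on top spaces gives \cite{FZ,Li}
\begin{equation}\label{eq:fusion}
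\Hom(\V_\lambda\boxtimes\V_\mu,\V_\nu)\cong\Hom_G(L_\lambda\otimes L_\mu,L_\nu).
\end{equation}

The twist on $\V_\lambda$ is $(-1)^{s|\lambda|}$, which is multiplicative under fusion. By the balancing equation the braiding is symmetric. By \cite[Theorem 1.1]{EP}, a simple object $X$ is rigid if the unit is a summand of some $Y\boxtimes X$ and $\dim\End X^{\boxtimes r}<r!$ for some $r$. Both conditions follow from \eqref{eq:fusion}. The lengths of tensor powers grow at most exponentially, so Deligne's theorem \cite{De} gives a fiber functor $\omega$ from $\cK_\pm$ to vector superspaces.

Let $X$ be induced from $U_0$, and let $\omega(X)$ have dimension $(d_0|d_1)$, with $d=d_0+d_1$. The algebra $\End X^{\boxtimes r}$ lies between the image of the group algebra of $S_r$ and $\End_\C\omega(X)^{\otimes r}$. By super Schur--Weyl duality, $(\dim\End X^{\boxtimes r})^{1/2r}\to d$. The same argument applies to $U_0$ in $\Rep G$, so $d=\dim U_0$.

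Under \eqref{eq:fusion}, the braiding acts on $\Hom(X\boxtimes X,\V_\nu)$ as the flip of $U_0\otimes U_0$ times $(-1)^{C(\nu)/2-s}$. For $L_\nu\subset U_0\otimes U_0$, the exponent is $1$ or $-1$, or it is $-s$ for $\nu=0$ in types $B$ and $C$. It is odd in every case. Hence the symmetric square of $X$ is induced from $\Lambda^2U_0$, and its image under $\omega$ has total dimension $\binom d2$, by the same growth argument. But the symmetric square of $\omega(X)$ has total dimension $\binom d2+d_0$. Thus $d_0=0$, and $\omega(\V_\lambda)$ has pure parity $|\lambda|$.

After the change of sign, $\cK_\pm$ is therefore Tannakian. It is equivalent to $\Rep G'$ for an algebraic group $G'$, which is reductive because $\cK_\pm$ is semisimple. By \eqref{eq:fusion}, $\cK_\pm$ has no nontrivial tensor subcategory with finitely many simple objects, so $G'$ is connected. By \cite[Theorem 1.2]{KLV}, an isomorphism between the Grothendieck semirings of two connected reductive groups comes from an isomorphism of the groups. This completes the proof.
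\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:FT}, existence]
The algebra $\C[G]=\bigoplus L_\lambda\otimes L_{\lambda^*}$ is commutative in the ind-completion of $\Rep G$. It has no nonzero proper ideals there, and the second copy of $G$ acts on it by automorphisms. Proposition~\ref{prop:tannaka} turns it into a supercommutative algebra $A_\pm$ in the ind-completion of $\cK_\pm$, whose twist has square one. Such an algebra is the same as a vertex superalgebra extension of $V^\pm$ \cite{HKL,CKL,CMY}. Ideals of this extension are ideals of the algebra object, so $A_\pm$ is simple.
\end{proof}

\section{Reconstruction and equivalence of categories}\label{sec:rec}

Since $k_++k_-$ is minus the Killing form, the relative semi-infinite cohomology $H^{\rel,p}(M\otimes M')$ of $\fa$ is defined for $M\in\KL_+$ and $M'\in\KL_-$. Our Weyl modules are free over $t^{-1}\fa[t^{-1}]$ and cofree over $t\fa[t]$. The vanishing theorem of \cite{FGZ} thus gives
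\begin{equation}\label{eq:FGZ}
H^{\rel,p}(\V_\lambda^+\otimes\V_\mu^-)=\delta_{p,0}\,(L_\lambda\otimes L_\mu)^G,
\end{equation}
represented in the product of the top spaces. For a rational $G$-module $F$ and for $M\in\KL_\pm$, put
\[
\Phi_\pm(F)=(F\otimes A_\pm)^G,\qquad\Psi_\pm(M)=H^{\rel,0}(M\otimes A_\mp).
\]
These exact functors exchange $L_\lambda$ and $\V_\lambda^\pm$, and shift the parity by $|\lambda|$. The cohomology in nonzero degrees vanishes.

\begin{lemma}\label{lem:torsor}
Let $R$ be a commutative algebra with an action of $G\times G$, isomorphic to $\C[G]$ as a module. If no nonzero proper ideal is stable under the first factor, then $R\cong\C[G]$ as a $G\times G$-algebra.
\end{lemma}

\begin{proof}
As $R$ has countable dimension, there is a homomorphism $R\to\C$. It induces an algebra map $R\to\C[G]$ that intertwines the first factor with left translations. This map is injective by hypothesis, and bijective because the multiplicities agree. The second factor must then act by right translations through an endomorphism of $G$. That endomorphism preserves the class of each $L_\lambda$, so it is inner, and it can be removed by a right translation.
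\end{proof}

\begin{theorem}\label{thm:rec}
The functors $\Phi_\pm$ and $\Psi_\pm$ are mutually inverse equivalences between vertex superalgebras with a rational $G$-action and vertex superalgebras $V$ with a homomorphism $V^\pm\to V$ for which $V\in\KL_\pm$. If $F=\Psi_\pm(V)$, they also identify $G$-equivariant $F$-modules with $V$-modules in $\KL_\pm$.
\end{theorem}

\begin{proof}
Put $R=H^{\rel,0}(A_+\otimes A_-)$ and $\cD=(A_+\otimes A_-)^G=\bigoplus\V^+_{\lambda^*}\otimes\V^-_\lambda$. Both are purely even. The algebra $R$ is concentrated in weight zero, and $\cD$ has nonnegative weights. So $R$ and the weight zero part $\cD_0$ are commutative algebras. Each is isomorphic to $\C[G]$ as a $G\times G$-module, the action on $\cD_0$ coming from the currents.

In $A_\pm$, consider the $V^\pm$-component of the product of the summands $\lambda$ and $\lambda^*$. It is the invariant pairing tensored with a nonzero intertwining operator. By \eqref{eq:fusion}, the leading coefficient of that operator is again a nonzero invariant pairing. It follows that in both $R$ and $\cD_0$ the coefficient of $1$ in a product is a nondegenerate bilinear form. The invariants of either factor $G$ are $\C1$, so a nonzero ideal stable under one factor contains $1$. Lemma~\ref{lem:torsor} gives $R\cong\cD_0\cong\C[G]$.

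In particular $\Psi_\pm\Phi_\pm(F)=(F\otimes R)^G\cong F$, compatibly with vertex operators.

In the other direction, $\Phi_\pm\Psi_\pm(M)=H^{\rel,0}(M\otimes\cD)$. The inclusion of $\cD_0$ extends to a vertex algebra map $\C[J_\infty G]\to\cD$. It intertwines left and right translations with the two actions of $\fa[t]$. Indeed, it does so on $\C[G]$, and on both sides $x_{(p)}$ acts by derivations with $[\partial,x_{(p)}]=-px_{(p-1)}$. Let left translations correspond to the currents used in the cohomology.

The coaction $\delta:M\to M\otimes\C[J_\infty G]$, $(\delta v)(g)=gv$, takes values in the diagonal $\fa[t]$-invariants. These are relative cocycles. We obtain a natural $\fa[t]$-linear map
\[
\eta:M\longrightarrow H^{\rel,0}(M\otimes\cD).
\]
The commutator formula for the currents integrates to $g\,Y(v,z)v'=Y(g_zv,z)\,gv'$, where $g_z(t)=g(t+z)$. This says that $\delta(Y(v,z)v')=Y(\delta v,z)\delta v'$. So $\eta$ respects vertex operators, for algebras and for modules.

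For $M=\V_\lambda^\pm$ the target of $\eta$ is $\V_\lambda^\pm$. The map $\eta$ is graded, and by \eqref{eq:FGZ} it is a nonzero scalar $c$ on the top space. The image of $\eta-c$ is a graded $\fa[t]$-submodule that misses the top space. It is zero, because $\V_\lambda^\pm$ is simple. By Lemma~\ref{lem:ss}, $\eta$ is an isomorphism of $\widehat\fa$-modules for every $M$.
\end{proof}

\begin{cor}\label{cor:dict}
Let $V$ be graded, with currents of weight one, and let $F=\Psi_\pm(V)$.
\begin{enumerate}
\item $\ch V=\ch V^\pm\cdot\nabla^{\pm1}\ch F$.
\item Ideals of $V$ correspond to $G$-stable ideals of $F$. Subalgebras of $V$ containing the currents correspond to $G$-stable subalgebras of $F$.
\item $F^G$ is the commutant of the currents in $V$. An element of $F^G$ is central in $V$ if and only if it is central in $F$.
\item $F\cong V/t^{-1}\fa[t^{-1}]V$ as vector spaces, compatibly with $\partial$ and with multiplication by central elements of $V$.
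\end{enumerate}
\end{cor}

\begin{proof}
Write $V=\bigoplus\V^\pm_\lambda\otimes M_\lambda$, so that $F=\bigoplus L_\lambda\otimes M_\lambda$. This gives (1), and (2) and (3) follow from Theorem~\ref{thm:rec}. For (4), write $\partial=L_{-1}+\partial'$ on $V$, with $L_{-1}$ the Sugawara operator. Then $\partial'$ acts on the $M_\lambda$. It induces the translation on the coinvariants, and also on $F$, because \eqref{eq:FGZ} is concentrated in weight zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:FT}, uniqueness]
Let $A'$ have the stated properties. Then $\Psi_\pm(A')$ is even and concentrated in weight zero. By Corollary~\ref{cor:dict}(2) it satisfies the hypotheses of Lemma~\ref{lem:torsor}. Hence $A'\cong\Phi_\pm(\C[G])\cong A_\pm$.
\end{proof}

\section{Large and critical level duality}

By Theorem~\ref{thm:rec}, each duality follows once $\Psi_\pm$ of the critical level algebra has been identified.

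\subsection{The Lie algebra at the critical level}

\begin{proof}[Proof of \eqref{eq:1} and \eqref{eq:2}]
Let $V=W_{-h_1^\vee}(\g_1,f_1)$ and $F=\Psi_-(V)$. By (W1) and (W3),
\[
\ch V=\ch V^-\cdot\ch Z_1\cdot\ch F_1/\ch Z_2 .
\]
Lemma~\ref{lem:char} and Corollary~\ref{cor:dict}(1) give $\ch F=\ch F_2$. The parity on $F$ is the action of $-1\in G$. Thus the even part of $F$ is $\C$ in weight zero and vanishes in the weights in $(0,N_2]$.

Since the $w_r$ vanish in $V$, it is generated by the currents and the $\Gamma_u$. The $\Gamma_u$ are killed by $t\fa[t]$ for reasons of weight. By Corollary~\ref{cor:dict}(2), $F$ is generated by the corresponding odd fields $X_u$, of weight $(N_2+1)/2$. Their singular OPE coefficients are even and have weight at most $N_2$. Hence
\[
X_u(z)X_v(w)\sim c\,\langle u,v\rangle(z-w)^{-N_2-1}
\]
for some $c\in\C$.

Suppose that $c=0$. Then $F$ is supercommutative and has an augmentation $F\to\C$. Applying $\Phi_-$ gives a homomorphism $V\to V^-$ that is the identity on the currents. On symbols it gives a $G$-equivariant section $\fa^*\to S$ of the projection $S\to\fa^*$, along which all $p_r$ vanish. The image is fixed by $-1\in G$. So for every $x\in\fa$ it contains a nilpotent block diagonal matrix $(y,x)$, which is absurd.

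Therefore $c\neq0$, and $F$ is a nonzero quotient of the simple algebra $F_2$. So $F\cong F_2$, and $V$ is simple by Corollary~\ref{cor:dict}(2).
\end{proof}

\subsection{The Drinfeld--Sokolov reduction of the superalgebra}

\begin{proof}[Proof of Theorem~\ref{thm:DS}]
Let $W=W^{\crit}(\g_2,f_2)$ and $F=\Psi_+(W)$. By Lemma~\ref{lem:char}, $\ch F=\ch B$. The algebra $F$ is purely even. It is generated by the central subalgebra $Z_2$ and by fields $\beta_u$ of weight $(N_1+1)/2$, corresponding to the $\Gamma_u$. By (W1) and Corollary~\ref{cor:dict}(4), the $\partial^p\beta_u$, with $u$ in a basis of $U$, are linearly independent over $Z_2$.

\emph{Step 1: $F$ is commutative.}
By the character, the part of $F$ fixed by $-1\in G$ coincides with $Z_1$ in weights at most $N_1$. So $P_{u,v}=[\beta_u{}_\lambda\beta_v]$ lies in $Z_1[\lambda]$.

Let $u_a,u^a$ be dual bases of $U$ for an invariant form, symmetric in types $A$, $B$ and skew in type $C$. Put
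\[
Q=\sum_a:\beta_{u_a}\partial^{\,j-N_1-1}\beta_{u^a}:\ \in F^G.
\]
The exponent is $0$ in types $A$, $B$ and $1$ in type $C$. By the first fundamental theorem of invariant theory, the weight $j$ part of $B^G$ has dimension $\dim(Z_1)_j+1=\dim(Z_2)_j$. (The determinants in type $B$ have weight at least $m(N_2+1)>j$.) Hence $(F^G)_j=(Z_2)_j$, and $Q$ is central.

As the $P_{u,v}$ are central, Wick's formula expresses $0=[\beta_u{}_\lambda Q]$ as a $Z_1[\lambda]$-linear combination of the $\beta_v$ and $\partial\beta_v$. The coefficient of $\partial^{\,j-N_1-1}\beta_{u^a}$ is a nonzero multiple of $P_{u,u_a}$. So all $P_{u,v}$ vanish.

\emph{Step 2: $F$ is generated by $Z_1$ and the $\beta_u$.}
Let $F'$ be the subalgebra that they generate, and suppose $F'\neq F$. Choose the least $r\in E_2\setminus E_1$ with $w_r\notin F'$. Then $F$ and $F'$ agree in weights below $r$. Hence there is a graded $G$-invariant homomorphism $F\to\C[\epsilon]$, with $\epsilon$ of weight $r$, sending $w_r$ to $\epsilon$. Applying $\Phi_+$ gives a homomorphism $W\to V^+\otimes\C[\epsilon]$ that fixes the currents. It sends $w_l$ to $\delta_{l,r}\epsilon$ for \emph{every} $l\in E$, including $l>N_2$.

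Pass to symbols and specialize at a generic point of $\fa^*$. We get a $\C[\epsilon]$-point $(y,x)$ of $S$, with $x$ invertible, such that $\tr y^l-\tr x^l=\delta_{l,r}\epsilon$ for all $l\geq1$. Equivalently,
\[
\det(1-\zeta y)=(1-\epsilon\zeta^r/r)\det(1-\zeta x).
\]
The left side has degree at most $N_2$. The right side has degree $r+\dim U_0\geq j+\dim U_0>N_2$. This is a contradiction.

Thus $B$ surjects onto $F$, and the characters show that $B\cong F$. The center of $W$ is $B^G$ by Corollary~\ref{cor:dict}(3).
\end{proof}

We shall use the following points of $S\subset\g_2$ twice. For $x\in\fa$, let $\xi_x=(y,x)$ be the $\C[\epsilon]$-point with $\det(1-\zeta y)=\det(1-\zeta x)+\epsilon\zeta^j$. Taking logarithms gives
\begin{equation}\label{eq:xi}
\sum_{r\geq1}p_r(\xi_x)\frac{\zeta^r}r=-\frac{\epsilon\zeta^j}{\det(1-\zeta x)}.
\end{equation}
So all $p_r(\xi_x)$ lie in $\C\epsilon$, and they vanish for $r\in E_1$. For each $r\in E\setminus E_1$ we have $p_r(\xi_x)\neq0$ when $x$ is generic.

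\subsection{The renormalized specialization}

Let $\cW$ be the $W$-superalgebra of $(\g_2,f_2)$ over $\C[\kappa]$, so that $W=\cW/\kappa\cW$. Put $\kappa=\sigma^2$. Let $\cW^\sharp\subset\cW\otimes_{\C[\kappa]}\C[\sigma^{\pm1}]$ be the vertex subalgebra over $\C[\sigma]$ generated by $\cW_{\bar0}$ and $\sigma^{-1}\cW_{\bar1}$. The renormalized specialization is $W^\sharp=\cW^\sharp/\sigma\cW^\sharp$.

Let $I\subset W$ be the ideal generated by the odd part. By Theorem~\ref{thm:DS} and Corollary~\ref{cor:dict}(2), it corresponds to the ideal of $B$ generated by the $\beta_u$. So $W/I=V^+\otimes Z_1$. For $r\in E_2\setminus E_1$, subtract from $w_r$ its image in $Z_1$, and call the resulting central element $v_r\in I$. Then
\[
J^x,\qquad w_r\ (r\in E_1),\qquad\Gamma_u,\qquad v_r\ (r\in E_2\setminus E_1)
\]
freely generate $W$. The ideal $I$ is spanned by the PBW monomials that contain a $\Gamma$ or a $v$, since the other monomials map to a basis of $W/I$. Lift these fields to free generators of $\cW$, denoted by the same letters.

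\begin{prop}\label{prop:lattice}
The algebra $\cW^\sharp$ is freely strongly generated over $\C[\sigma]$ by $J^x$, $w_r$, $\sigma^{-1}\Gamma_u$ and $\sigma^{-2}v_r$. The fields $w_r$, $r\in E_1$, are central in $W^\sharp$.
\end{prop}

\begin{proof}
Give $J,w,\Gamma,v,\kappa$ the degrees $0,0,1,2,2$. We claim that, for generators $a,b$ and $p\geq0$, every PBW monomial of $a_{(p)}b$ has degree at least $\deg a+\deg b$.

An odd monomial has odd degree. This settles the pairs with $\deg a+\deg b\leq1$. A product involving a $v$ is divisible by $\kappa$, because $v$ is central in $W$. With parity, this settles $(v,J)$, $(v,w)$ and $(v,\Gamma)$. For $(\Gamma,\Gamma)$, the product is even and lies in $I$ modulo $\kappa$.

For $(v,v)$, let $T_p$ be the operator on $W$ induced by $\kappa^{-1}(v_r)_{(p)}$. It preserves parity and satisfies
\[
T_p(b_{(l)}c)=b_{(l)}T_pc+\sum_{i\geq0}\binom pi(T_ib)_{(p+l-i)}c .
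\]
The even part $I_{\bar0}$ is spanned by the $b_{(l)}c$ with $b,c$ odd, so $T_p$ preserves it. Hence $T_pv_{r'}\in I_{\bar0}$, which proves the claim.

The claim says that the singular OPEs of the rescaled generators lie in the $\C[\sigma]$-span of their PBW monomials. By the usual reordering induction on weight, this span is a vertex subalgebra. It contains $\cW_{\bar0}$ and $\sigma^{-1}\cW_{\bar1}$. Conversely, $v_r$ is a sum of products of two odd elements modulo $\kappa\cW_{\bar0}$, so $\sigma^{-2}v_r\in\cW^\sharp$. The span is therefore $\cW^\sharp$.

Finally, $(w_r)_{(p)}\cW\subset\sigma^2\cW$ for $p\geq0$. So $w_r$ commutes with the images of $\cW_{\bar0}$ and $\sigma^{-1}\cW_{\bar1}$, which generate $W^\sharp$.
\end{proof}

\begin{proof}[Proof of \eqref{eq:3} and \eqref{eq:4}]
Let $V$ be the quotient of $W^\sharp$ by the ideal generated by the $w_r$, $r\in E_1$. Put $F=\Psi_+(V)$. Proposition~\ref{prop:lattice} and Lemma~\ref{lem:char} give $\ch F=\ch F_1$. The image of $\cW$ in $V$ is $V^+$, and $V$ is generated by the currents and the $\sigma^{-1}\Gamma_u$. As in the proof of \eqref{eq:1}, $F$ is therefore generated by even fields with
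\[
X_u(z)X_{u'}(w)\sim c\,\langle u,u'\rangle(z-w)^{-N_1-1}.
\]
We must show that $c\neq0$.

Suppose that $c=0$. Then $F$ is commutative, so the commutant of the currents is central in $V$. Put $v=v_j$, and let $v'\in V$ be the image of $\sigma^{-2}v$. Since $\fa[t]v\subset\kappa\cW$, we have $\fa[t]v'\subset V^+$. By Lemma~\ref{lem:ss}, $v'$ is the sum of an element of $V^+$ and an element of the commutant. It follows that $v'_{(1)}v'\in V^+$.

Write $v_{(1)}v=\kappa h$, and let $h_0\in I$ be the image of $h$ in $W$. Then $v'_{(1)}v'$ is the image of $\sigma^{-2}h$. Modulo $V^+$, it is given by those monomials of $h_0$ that have degree $2$ and contain no $w$. By Proposition~\ref{prop:lattice}, there can be no such monomials. So every monomial of $h_0$ contains a $w$, a $\Gamma$, or two $v$'s. By \eqref{eq:xi},
\begin{equation}\label{eq:vanish}
\bar h_0(\xi_x)=0\qquad\text{for all }x\in\fa .
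\end{equation}

We now compute $\bar h_0$. In $W$, the field $v$ is the class of a central element $a\in V^{\crit}(\g_2)$ of weight $j$. Its symbol $\bar a$ is $p_j$ plus products of at least two $p_r$. Let $\hat a$ be the same PBW expression over $\C[\kappa]$, and write $\hat a_{(1)}\hat a=\kappa a'+O(\kappa^2)$. Then $a'$ is central. In the Drinfeld--Sokolov complex, the lift $v$ has a representative $\hat a+\kappa b$. Since $a$ is central in the complex at $\kappa=0$, the term $\kappa b$ does not affect $v_{(1)}v$ modulo $\kappa^2$. Thus $h_0$ is the class of $a'$.

The symbol of $a'$ is its part of PBW length $2j-2$. A contraction involving the level lowers the length by two. So this part comes from exactly one such contraction between the leading terms, and $\overline{a'}=(d\bar a,d\bar a)$. We have $(dp_r,dp_l)=rl\,p_{r+l-2}$, up to a multiple of $p_{r-1}p_{l-1}$ in type $A$. Hence $\bar h_0$ is $j^2p_{2j-2}$ plus products of at least two $p_r$. Since $2j-2\in E\setminus E_1$, \eqref{eq:xi} gives $\bar h_0(\xi_x)\neq0$ for generic $x$. This contradicts \eqref{eq:vanish}.

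Therefore $F\cong F_1$, and $V$ is simple. The central elements of positive weight generate a proper ideal of $W^\sharp$ that contains the $w_r$. So $V$ is the centerless quotient $W_{-h_2^\vee}(\g_2,f_2)$. This completes the proof of Theorem~\ref{thm:main}.
\end{proof}

\section{Centers and representation theory}

\subsection{The center of the affine vertex superalgebra}

\begin{proof}[Proof of Theorem~\ref{thm:center}]
For $\g=\mathfrak{gl}_{N|m}$, take $G=GL_m$, $N_2=N$, $N_1=N-m$ and $E=\{1,2,3,\dots\}$. For $\g=\mathfrak{osp}_{2l+1|2m}$, take the data of type $C$ with $n=l-m$. We now allow $N_1=0$.

Facts (W1) and (W2) hold for $\g$, since their proofs use only a nondegenerate invariant form and an $\mathfrak{sl}_2$-triple. The elements $w_r$, $r\in E$, are provided by \cite{MR,MN}. For $\mathfrak{gl}_{N|m}$ the constraint $p_1=0$ on $S$ is absent. Lemma~\ref{lem:char}, the proof of Theorem~\ref{thm:DS} and \eqref{eq:xi} do not use $\g_1$, and they apply word for word. So the center of $W=W^{\crit}(\g,f_2)$ is $B^G$, with $B$ given by the formula of Section~\ref{sec:limits}.

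\emph{The center of $V^{\crit}(\g)$ embeds into $B^G$.}
Suppose that a nonzero homogeneous central element maps to zero. By (W2), its leading term is a nonzero $\g[t]$-invariant polynomial on $J_\infty\g$ that vanishes on $J_\infty S$. Consider the lowest order term of its Taylor expansion at the constant arc $f_2$. This term is invariant under translations by $[\g,f_2][[t]]$ and vanishes on $\g^e[[t]]$. As $\g=[\g,f_2]\oplus\g^e$, it is zero, a contradiction.

\emph{The $w_r$ generate $B^G$.}
By the first fundamental theorem for $GL_m$ and $Sp_{2m}$, $B^G$ is generated by $Z_1$ and the invariants quadratic in the $\partial^p\beta_u$. Modulo derivatives, there is one quadratic invariant $Q_r$ in each weight $r\in E\setminus E_1$, and there are no others. Suppose inductively that the $Q_{r'}$ with $r'<r$ are differential polynomials in the $w_{r'}$ with $r'<r$. Then $w_r=cQ_r+P$, where $P$ is such a differential polynomial of weight $r$. The symbol of $P$ is a sum of products of at least two $p_{r'}$, so it vanishes at $\xi_x$. But $p_r(\xi_x)\neq0$ for generic $x$. Hence $c\neq0$, and the induction continues.

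So the center of $V^{\crit}(\g)$ maps isomorphically onto $B^G$ and is generated by the $w_r$.
\end{proof}

\subsection{Modules at the critical level}

Let $V=W_{-h_1^\vee}(\g_1,f_1)$, and let $\mathcal B$ be the category of finite length $V$-modules that lie in $\KL_-$. Let $\Lambda$ be the exterior algebra on $\C^{N_2}\otimes U$.

\begin{cor}\label{cor:modules}
The category $\mathcal B$ is equivalent to that of finite-dimensional $G$-equivariant $\Lambda$-modules. Its simple objects correspond to the $L_\lambda$. Their projective covers correspond to $\Lambda\otimes L_\lambda$ and have Loewy length $2mN_2+1$. Moreover,
\[
\operatorname{Ext}^\bullet_{\mathcal B}(V,V)\cong\C[\C^{N_2}\otimes U]^G .
\]
\end{cor}

\begin{proof}
By Theorems~\ref{thm:main} and~\ref{thm:rec}, $V$-modules in $\KL_-$ are the same as $G$-equivariant $F_2$-modules whose parity is the action of $-1\in G$. The modes $(X_u)_{(p)}$ with $0\leq p<N_2$ are supercentral and generate $\Lambda$. Those with $p\geq N_2$ are perfectly paired with those with $p<0$.

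As in \cite[Section 6.2]{CDS}, every $F_2$-module is therefore the tensor product of the Fock space of the paired modes with a $\Lambda$-module, namely the joint kernel of the modes with $p\geq N_2$. This decomposition is $G$-equivariant, which gives the equivalence. The algebra $\Lambda$ is local with $2mN_2$ generators, which gives the simple and projective objects. The Koszul resolution gives $\operatorname{Ext}^\bullet_\Lambda(\C,\C)=\C[\C^{N_2}\otimes U]$, and taking $G$-invariants is exact.
\end{proof}

\end{document}
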